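\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\TC}{\mathsf{TC}^0}
\newcommand{\ser}{\mathrm{ser}}
\newcommand{\doc}{\mathrm{doc}}
\newcommand{\least}{\mathrm{least}}
\newcommand{\fork}{\mathrm{fork}}
\newcommand{\lcp}{\mathrm{lcp}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\near}{\mathrm{Near}}
\newcommand{\op}{\mathtt{[}}
\newcommand{\cl}{\mathtt{]}}

\begin{document}
\title{Constant-depth circuits over trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study regular languages of unranked finite trees, with each tree given as its sequence of tags. We prove that it is undecidable if such a language belongs to $\AC$, or equivalently, if it can be defined in first-order logic with arbitrary numerical predicates. The same follows for visibly pushdown languages. The main ingredient is an upper bound: constant-depth circuits can test if two strings encode the same word, even when the two encodings give different widths to the letters.
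\end{abstract}
\maketitle

\section{Introduction}
A decidable characterization of a logic is an algorithm that reads a finite automaton and says whether its language is definable in the logic. For words, two such algorithms are classical. One is for first-order logic with the order on positions~\cite{schutz,mp}. The other, due to Barrington, Compton, Straubing and Th\'erien~\cite{bcst}, is for first-order logic with arbitrary numerical predicates, which is the circuit class $\AC$.

There has been a long effort to carry these results over to trees. Algorithms are known for first-order logic with the child relation~\cite{bs}, for two-way unary temporal logic~\cite{boj} and for two-variable logic with the descendant and sibling orders~\cite{ps}. See~\cite{bsw} for the algebraic approach to stronger logics.

This paper is about the tree version of the second classical result. We write a tree as its sequence of opening and closing tags, and ask which regular tree languages are then in $\AC$. The question is usually phrased for visibly pushdown languages. Krebs, Lange and Ludwig~\cite{kll} gave an algorithm for visibly counter languages. G\"oller and Grosshans~\cite{gg} gave an algorithm that answers the general question, except when the input is equivalent to a union of what they call \emph{intermediate} languages. The basic examples are the languages $L_{k,l}$, for $k\neq l$, with grammar
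\[
 S\to\varepsilon\ \mid\ ac^{k-1}\,S\,b_1\ \mid\ ac^{l-1}\,S\,b_2\ .
\]
They left membership in $\AC$ open for every intermediate language, and conjectured that the answer is the same for all of them. Either form of the conjecture would have given a decidable characterization.

Our main result, Theorem~\ref{thm:main}, implies that no decidable characterization exists. In particular, the conjecture is false. Most of the work goes into an upper bound, Theorem~\ref{thm:align}, which shows among other things that every $L_{k,l}$ is in $\AC$. This may be unexpected, since finding the letter $b_i$ that matches a given $a$ looks like a counting problem.

Section~\ref{sec:why} gives the background of the problem, and Section~\ref{sec:defs} has the definitions. The results are stated in Section~\ref{sec:main}. In Section~\ref{sec:graphs} we derive undecidability from the upper bound, which is then proved in Sections~\ref{sec:step} and~\ref{sec:align}. Section~\ref{sec:promise} shows that undecidability persists when the input is promised to be well formed.

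\section{Why constant-depth circuits}\label{sec:why}
\subsection{The case of words}
By~\cite{bcst}, the following are equivalent for a regular word language.
\begin{enumerate}
\item It is in $\AC$.
\item It is first-order definable using the order and modular predicates.
\item For each $m$, the image of the words of length $m$ in the syntactic monoid contains no nontrivial group.
\end{enumerate}
The last condition can be tested. Thus over words, a resource as wild as nonuniform circuits has a finite algebraic description. Regular tree languages also have finite syntactic objects, such as the forest algebras used in~\cite{boj}, and so one could hope for a similar description. Our result rules out every effective condition on these objects.

\subsection{XML}
A schema for XML documents describes a regular tree language, and a validator receives the document as a string of tags. Validation is always possible in logarithmic depth~\cite{dymond}. Our problem is to recognize the schemas for which constant depth is enough.

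The usual proofs of undecidability for context-free languages do not apply, because universality and equivalence are decidable for tree automata. Another source of undecidability for trees, used in~\cite{bojtwa}, concerns the separation of two languages. The source here is different. A tree automaton can allow the opening and closing tags to drift apart, and it is undecidable whether this drift can accumulate.

\section{Basic definitions}\label{sec:defs}
\subsection{Trees}
Trees are finite, unranked and sibling-ordered. As in~\cite{boj}, leaves and inner nodes have separate labels. One inner label will be enough for us. The \emph{serialization} of a leaf is its label. The serialization of a tree whose root has subtrees $t_1,\ldots,t_n$ is
\[
 \op\ \ser(t_1)\cdots\ser(t_n)\ \cl\ .
\]
If $L$ is a regular tree language, then $\ser(L)$ is a visibly pushdown language~\cite{am}, and an automaton for it can be computed from one for $L$.

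\subsection{Circuits}
The class $\AC$ consists of the languages and functions computed by families of circuits of constant depth and polynomial size, with negation and with unbounded fan-in conjunction and disjunction. No uniformity is required. A language is in $\AC$ if and only if it is first-order definable with arbitrary numerical predicates~\cite{imm}. Adding gates that count modulo a prime $p$ gives $\AC[p]$, and adding majority gates gives $\TC$. Completeness for $\TC$ is under constant-depth Turing reductions.

When describing circuits, we freely use a constant number of nested quantifiers over sets of polynomial size, and arbitrary operations on numbers with $O(\log n)$ bits. We need two known facts.

\begin{fact}[\cite{razborov,smolensky}]\label{fact:maj}
For every prime $p$, majority is not in $\AC[p]$, and hence not in $\AC$.
\end{fact}

\begin{fact}[\cite{ajtai,abo}]\label{fact:count}
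For every constant $c$, there are $\AC$ circuits that input $n$ bits and output their sum with an additive error of at most $n/\lceil\log_2 n\rceil^c$.
\end{fact}

\subsection{Encodings}
Let $\Gamma$ be a finite alphabet. A \emph{width function} is a map $\omega:\Gamma\to\{1,2,\ldots\}$. The \emph{$\omega$-encoding} of a word $x\in\Gamma^*$ is obtained by following each letter $a$ with $\omega(a)-1$ blanks. The positions where the codes of letters begin, together with the position where the encoding ends, are called \emph{cuts}. The \emph{index} of a cut is the number of letters of $x$ before it. A circuit of input length $n$ receives encodings of length at most $n$, padded with a further special symbol.

In general, computing the index of a cut is as hard as majority.

\section{The main result}\label{sec:main}
\begin{thm}\label{thm:main}
Given a deterministic Turing machine $M$, one can compute a regular tree language $L$ such that:
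\begin{itemize}
\item if $M$ accepts the empty word, then $\ser(L)$ is in $\AC$;
\item if $M$ rejects the empty word, then $\ser(L)$ is $\TC$-complete.
\end{itemize}
\end{thm}

No decidable set contains all machines that accept the empty word and none that reject it. Together with Fact~\ref{fact:maj}, this gives:

\begin{cor}\label{cor:undec}
It is undecidable if the serialization of a regular tree language is in $\AC$. The same holds for $\AC[p]$, for each prime $p$, and for visibly pushdown languages in place of tree languages.
\end{cor}

The first item of Theorem~\ref{thm:main} rests on the following theorem. Although a circuit cannot compute the indices in either one of two encodings, it can tell when two indices are equal.

\begin{thm}[Alignment]\label{thm:align}
Let $\omega,\omega'$ be width functions on $\Gamma$. There are $\AC$ circuits that input the $\omega$-encoding of a word $x$ and the $\omega'$-encoding of a word $x'$, and decide if $x=x'$. If so, they also output the set of pairs of cuts that have the same index.
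\end{thm}

\begin{cor}
Every language $L_{k,l}$ is in $\AC$. Some intermediate languages are not.
\end{cor}
\begin{proof}
For $L_{k,l}$, first check that the input is in $(ac^{k-1}+ac^{l-1})^*(b_1+b_2)^*$, which is a local condition. The first part is then an encoding of a word over two letters with widths $k$ and $l$. The reverse of the second part is an encoding with widths $1$ and $1$. Apply Theorem~\ref{thm:align}.

The algorithm of~\cite{gg} inputs a visibly pushdown language and correctly reports one of three things: it is in $\AC$; it is hard for counting modulo some $m\ge2$, and so not in $\AC$; or it is constant-depth equivalent to a finite disjoint union of intermediate languages. If all intermediate languages were in $\AC$, this algorithm would decide membership in $\AC$, contradicting Corollary~\ref{cor:undec}.
\end{proof}

\section{Undecidability}\label{sec:graphs}
In this section we prove Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:align}.

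A \emph{weighted graph} consists of an alphabet $\Sigma$ and two relations $E_0,E_1$ on $\Sigma^+$. A pair $(u,v)\in E_d$ is called an edge of weight $d$ from $u$ to $v$. We require that edges join words of equal length, and that $E_0$ contains the identity. We also require that both relations are in $\AC$ and are given by finite automata over $\Sigma\times\Sigma$.

A \emph{unit cycle} is a closed walk of total weight $1$. A \emph{potential} is a function $\psi:\Sigma^+\to\{0,1\}$, computable in $\AC$, such that
\[
 \psi(v)-\psi(u)=d\qquad\text{for all }(u,v)\in E_d\ .
\]

\begin{prop}\label{prop:graph}
Given a weighted graph, one can compute a regular tree language $L$ such that $\ser(L)$ is in $\AC$ if the graph has a potential, and $\TC$-complete if the graph has a unit cycle.
\end{prop}

We first show how the proposition gives the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
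We may assume that the tape of $M$ is infinite to the right only, and that halting states have no transitions. We make $M$ reversible by recording its history, as in~\cite{bennett}.

A \emph{configuration} is a word with two tracks. The first track holds tape symbols, with a state written in exactly one cell. The second holds a sequence of transitions followed by blanks. We write $c\vdash c'$ if $c$ and $c'$ have equal length, the first track of $c'$ is obtained from that of $c$ by one transition, and the second track is obtained by writing this transition over the first blank. A configuration is \emph{initial} if both tracks are blank, except for the initial state in the first cell. Because of the second track, each configuration has at most one predecessor, and initial configurations have none.

Let $\Sigma$ consist of the letters of configurations and two new letters $0,1$. Apart from the identity, the edges are:
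\begin{itemize}
\item from $0c$ to $1c$, with weight $1$, if $c$ is initial;
\item from $1c$ to $1c'$ and from $0c'$ to $0c$, with weight $0$, if $c\vdash c'$;
\item from $1c$ to $0c$, with weight $0$, if the state of $c$ is rejecting.
\end{itemize}
These relations are first-order definable over $\Sigma\times\Sigma$, so this is a weighted graph.

If $M$ rejects, take a sufficiently long initial configuration. Follow its run forward with the letter $1$, and then backward with the letter $0$. This gives a unit cycle.

If $M$ accepts, let $\psi(1c)=1$ when $c$ is reachable from an initial configuration, and let $\psi$ be $0$ on all other words. Up to trailing blanks, only finitely many configurations are reachable, so $\psi$ is in $\AC$. No rejecting configuration is reachable. If $c\vdash c'$, then $c$ is reachable if and only if $c'$ is, by the remark on predecessors. Hence $\psi$ is a potential.
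\end{proof}

It remains to prove Proposition~\ref{prop:graph}.

\subsection{The language}
We use two separators $\flat$ and $\sharp$. A \emph{block} is a word of $\Sigma^+$ followed by a separator. Consider two nonempty sequences of blocks
\[
 U=u_1a_1\cdots u_ma_m\qquad V=v_1b_1\cdots v_{m'}b_{m'}\qquad\text{with }a_i,b_i\in\{\flat,\sharp\}\ .
\]
Let $d_i$ be the number of $\sharp$'s among $a_1,\ldots,a_{i-1}$ minus their number among $b_1,\ldots,b_{i-1}$. The pair $(U,V)$ is \emph{correct} if $m=m'$, $d_{m+1}=0$, and
\[
 d_i\in\{0,1\}\quad\text{and}\quad(v_i,u_i)\in E_{d_i}\qquad\text{for all }i\le m\ .
\]
In a correct pair, $U$ and $V$ have equal length. Correctness can be checked by a finite automaton that reads $U$ and $V$ in parallel.

Let $U_1,\ldots,U_p$ and $V_1,\ldots,V_q$ be the letters of $U$ and $V$. We define
\[
 \doc(U,V)=\op\,\hat U_1\ \op\,\hat U_2\cdots\op\,\hat U_p\ *\ V_q\,\cl\cdots V_2\,\cl\ V_1\,\cl\ ,
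\]
where $\hat\sharp=\sharp\sharp$ and $\hat a=a$ for all other letters. If $p=q$, this is the serialization of a tree whose inner nodes form a path. The $i$-th node of the path has the leaves $\hat U_i$ on its left and the leaf $V_i$ on its right. Let $L$ be the set of such trees for correct pairs. It is regular, since a tree automaton can run the word automaton along the path.

One can check in $\AC$ that a string has the form $\doc(U,V)$. With majority gates one can then compute $U$, $V$ and the numbers $d_i$. Hence $\ser(L)$ is always in $\TC$.

\subsection{There is a unit cycle}
We reduce the question ``is $x_1+\cdots+x_n=k$?'', for bits $x_i$ and a fixed $k\le n$, to $\ser(L)$. Majority is a disjunction of such questions.

Let $\ell$ be the common length of the words on the cycle, and let $P=2(\ell+1)$. In the left half of a document, a block of this length takes $P$ positions if it ends with $\flat$, and $P+1$ positions if it ends with $\sharp$. By going $P$ times around the cycle, we get a walk $z_0,z_1,\ldots,z_N=z_0$ of total weight $P$. Let $H=2n(N+1)$.

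Each bit $x_i$ contributes one segment to $U$ and one to $V$.
\begin{itemize}
\item If $x_i=0$, both segments consist of $H$ blocks $z_0\flat$.
\item If $x_i=1$, the segment of $U$ has $H-1$ blocks and the segment of $V$ has $H$ blocks. Both start with the word $z_0$ and follow the walk. The word changes from $z_{j-1}$ to $z_j$ after block number $2nj$ in $U$, and after block number $2nj+n$ in $V$. The separator at a change is $\sharp$ if the edge has weight $1$. All other separators are $\flat$.
\end{itemize}
Finally, we append $k$ blocks $z_0\flat$ to $U$.

In both cases the segment of $U$ takes $HP$ positions of the document, because the $P$ extra symbols $\sharp$ make up for the missing block. So each symbol of $\doc(U,V)$ depends on at most one bit.

If $\sum x_i\ne k$, then $U$ and $V$ have different numbers of blocks, and the document is not in $\ser(L)$. Suppose that $\sum x_i=k$. Each segment of $U$ starts between $0$ and $n-1$ blocks earlier than the same segment of $V$. Hence the changes alternate: first $U$ moves along an edge, then $V$ moves along the same edge, and so on. Between these two moves, $(v_i,u_i)$ is that edge and $d_i$ is its weight. Elsewhere $v_i=u_i$ and $d_i=0$. So the pair is correct.

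\subsection{There is a potential}
The idea is to use $\psi$ to extract the same word from both halves of a correct document. Let $\Gamma=\{\bullet,-1,0,1,2\}$, and define
\[
 x(U)=\bullet^{|u_1|}\gamma_1\cdots\bullet^{|u_m|}\gamma_m\qquad\text{where}\quad\gamma_i=[a_i=\sharp]+\psi(u_i)-\psi(u_{i+1})\ .
\]
Here $[a_i=\sharp]$ is $1$ or $0$, and $\psi(u_{m+1})$ is taken to be $0$. Define $x(V)$ in the same way. Let $e_i=\psi(u_i)-\psi(v_i)$.

\begin{lem}\label{lem:correct}
The pair $(U,V)$ is correct if and only if $x(U)=x(V)$, $e_1=0$, and for all $i\le m$ we have $e_i\in\{0,1\}$ and $(v_i,u_i)\in E_{e_i}$.
\end{lem}
\begin{proof}
Either condition implies that $m=m'$ and $|u_i|=|v_i|$ for all $i$. The $i$-th numbers in $x(U)$ and $x(V)$ then differ by $(d_{i+1}-d_i)-(e_{i+1}-e_i)$. If the pair is correct, then $e_i=d_i$ for $i\le m+1$ by the definition of a potential, and the conditions follow. Conversely, $x(U)=x(V)$ and $e_1=0=d_1$ imply $e_i=d_i$ for $i\le m+1$. In particular $d_{m+1}=0$.
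\end{proof}

Let $\omega(\bullet)=2$, and $\omega(\gamma)=2+\gamma\ge1$ for numbers $\gamma$. Suppose that the $i$-th block of $U$ starts at position $p_i$ of the document, counting from $0$. Then $p_{i+1}-p_i=2|u_i|+2+[a_i=\sharp]$. It follows that in the $\omega$-encoding of $x(U)$, the $i$-th block starts at position
\[
 p_i-\psi(u_i)+\psi(u_1)\ .
\]
Hence this encoding can be computed in $\AC$. So can the encoding of $x(V)$ with all widths $1$, because every letter of $V$ takes two positions. By Theorem~\ref{thm:align}, we can test if $x(U)=x(V)$ and, if so, match each $u_i$ with $v_i$. The other conditions of Lemma~\ref{lem:correct} are then checked in parallel. This completes the proof of Proposition~\ref{prop:graph}.

\section{Telling two suffixes apart}\label{sec:step}
We now begin the proof of Theorem~\ref{thm:align}. The plan is to find polynomially many properties of words that distinguish any two suffixes of the same word, and which can be evaluated in any encoding. In an encoding we can compare factors exactly, but we can measure distances only approximately. The properties must therefore tolerate errors in distances.

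This section is purely combinatorial. Suppose that two suffixes start about $\delta$ apart. We show that either they are distinguished by a simple test, or the problem reduces to two suffixes of another word, which start much closer to each other.

Three of the ideas are borrowed. Taking the least item in a sliding window is the winnowing method of~\cite{winnow}. Replacing two neighbours by the place where they first differ comes from deterministic coin tossing~\cite{cv}. Treating periodic stretches separately is standard, see~\cite{robson,kk}.

\subsection{Tests}
Fix an order on $\Gamma$. Words are compared lexicographically, and $\lcp$ denotes the longest common prefix. Positions in a word $y$ are numbered from $0$. We write $y[a,b)$ for a factor and $y[a..]$ for a suffix. For $a<b<c\le|y|$, define
\[
 \least(a,b)=\min\{y[i..]:a\le i<b\}\qquad\fork(a,b,c)=\lcp(\least(a,b),\least(b,c))\ .
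\]
The \emph{fork} of a tuple $a_0<a_1<a_2<a_3\le|y|$ is $\fork(a_0,a_1,a_2)$. A \emph{test} is one of the following properties of such a tuple.
\begin{itemize}
\item The \emph{order test}: $\least(a_0,a_1)<\least(a_1,a_2)$.
\item The \emph{fork test}: $|\fork(a_0,a_1,a_2)|\le|\fork(a_1,a_2,a_3)|$.
\item The \emph{$N$-th power test}: $y[a_0..]$ begins with $y[a_0,a_0+\rho)^N$, where $\rho$ is the least period of $y[a_0,a_1)$.
\end{itemize}
Forks and tests do not depend on the letters before $a_0$.

Uncertain positions are described by intervals of integers. Let $Z,Z'$ be disjoint nonempty intervals. Their \emph{span} and \emph{gap} are the largest and the smallest distance between an element of $Z$ and an element of $Z'$. Their \emph{quality} is the gap divided by the span. A \emph{$(t,s,Z)$-tuple} is a tuple with $a_j\in t+js+Z$ for $j=0,1,2,3$.

From now on $\lambda=\lceil\log_2n\rceil$, and $n$ is sufficiently large with respect to $\Gamma$ and the width functions.

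\begin{prop}\label{prop:step}
Let $Z,Z'$ be disjoint intervals with span $\delta$, quality $q$ and $\min(Z\cup Z')=0$. Let $y$ be a word with $\lambda^4\delta\le|y|\le n$. There are $t\ge0$ and $s\ge3\delta$, with $t+3s\le\lambda^4\delta/4$, such that one of the following holds.
\begin{enumerate}
\item[(a)] Some test, with $N\le n$, has one value on all $(t,s,Z)$-tuples and the other value on all $(t,s,Z')$-tuples.
\item[(b)] There are disjoint intervals $Y,Y'$ with span at most $\delta/\lambda$ and quality at least $q-1/\lambda$, and a word $w$ of length $\max(Y\cup Y')<100\delta$, with the following properties.
\begin{itemize}
\item The fork of each $(t,s,Z)$-tuple is a prefix of $w$ with length in $Y$. Likewise for $Z'$ and $Y'$.
\item If $\alpha\in[t+2\delta,t+4\delta]$ and $\beta\in[t+9\delta,t+11\delta]$, then $w$ is a prefix of $\least(\alpha,\beta)$. The position where this least suffix starts does not change if letters are appended to $y$.
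\end{itemize}
\end{enumerate}
\end{prop}

The proof uses the following lemma twice.

\begin{lem}\label{lem:valley}
Let $\varphi$ be an injective function from a finite interval $I$ to a linear order, and let $r\ge1$. Call $c$ a \emph{valley} if $[c-r,c+r]\subseteq I$ and $\varphi(c)$ is the least value on $[c-r,c+r]$. Let $\mu(a)$ be the least value on $[a,a+r)$. If there is no valley, then there is an interval $I'\subseteq I$ of size at least $|I|/2-r-1$ such that $\mu$ is monotone on $\{a:[a,a+r)\subseteq I'\}$, and one of the following holds:
\begin{itemize}
\item \emph{(left)} the least value on any $[a,b)\subseteq I'$ with $b-a\ge r$ is $\mu(a)$;
\item \emph{(right)} the least value on any $[a,b)\subseteq I'$ with $b-a\ge r$ is $\mu(b-r)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $C$ be $I$ without its first and last $r$ points. Let $A$ be the set of points in $C$ that have no smaller value among the preceding $r$ points. Define $B$ in the same way for the following $r$ points. If $a\in A$, $b\in B$ and $a\le b$, then the least value on $[a-r,b+r]$ is attained in $[a,b]$, which gives a valley. So $B$ lies strictly before $A$. Hence the first half of $C$ avoids $A$, or the second half avoids $B$. Let $I'$ be that half.

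If $I'$ avoids $A$, then no point of $[a+r,b)$ has the least value on $[a,b)$, and (left) holds. Taking $b=a+r+1$ gives $\mu(a)\le\mu(a+1)$. The other case is symmetric.
\end{proof}

We now prove Proposition~\ref{prop:step}. By symmetry, assume that $Z$ is before $Z'$, and let $h=\max Z$. To \emph{aim $a_j$ at $c$} means to choose $t$ so that $t+js+h=c$. Then $a_j\le c$ in all $(t,s,Z)$-tuples and $a_j>c$ in all $(t,s,Z')$-tuples. In both kinds of tuples, each $a_i$ is within $\delta$ of $c+(i-j)s$.

Let $I_0$ be the set of integers in $[10\delta,\lambda^4\delta/8]$. There are four cases, and each assumes that the earlier ones do not apply. In all of them $0\le t\le\lambda^4\delta/8+11\delta$ and $3\delta\le s\le30\delta$, which gives the required bounds.

\subsection{There is a long repetition}
Suppose that two distinct suffixes start in $I_0$, at most $10\delta$ apart, and have a common prefix of length $100\delta$. If the first one starts at $i$, then the least period $\rho$ of $y[i,i+100\delta)$ is at most $10\delta$. By the theorem of Fine and Wilf~\cite{fw}, every factor of this word of length at least $20\delta$ also has least period $\rho$.

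Let $m$ be maximal such that $y[i,m)$ has period $\rho$. Choose $c\in[i+\delta,i+\delta+\rho)$ such that $N=(m-c)/\rho$ is an integer. Take $s=30\delta$ and aim $a_0$ at $c$. In all our tuples, $y[a_0,a_1)$ has least period $\rho$. So the $N$-th power test holds if and only if $a_0+N\rho\le m$, that is, $a_0\le c$. This gives (a).

\subsection{The suffixes have a valley}
Let $r=4\delta$. Suppose that $c$ is a valley of the function $i\mapsto y[i..]$ on $I_0$, with radius $r$. Take $s=3\delta$ and aim $a_1$ at $c$. The interval $[a_0,a_2)$ contains $c$ and lies within $[c-r,c+r]$. So the order test holds if and only if $c<a_1$. This gives (a).

\subsection{The forks have a valley}
Lemma~\ref{lem:valley} now gives an interval $I_1\subseteq I_0$ on which
\[
 f(a)=\least(a,a+r)
\]
is monotone. Let $g(u)=|\lcp(f(u),f(u+1))|$ if these two words differ, and $g(u)=\infty$ otherwise. If $b-a\ge r$, then $f(a)\neq f(b)$, since these suffixes start at different positions. As in any sorted list of words, we then have
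\begin{equation}\label{eq:sorted}
 |\lcp(f(a),f(b))|=\min\{g(u):a\le u<b\}\ ,
\end{equation}
and this common prefix is a prefix of $f(u)$ for all $u\in[a,b]$.

Consider a tuple inside $I_1$, with $s\ge5\delta$. Its consecutive entries are at least $r$ apart. Define $b_j=a_j$ if the lemma gave (left), and $b_j=a_{j+1}-r$ if it gave (right). In both cases $\least(a_j,a_{j+1})=f(b_j)$, and therefore
\begin{equation}\label{eq:fork}
 |\fork(a_j,a_{j+1},a_{j+2})|=\min\{g(u):b_j\le u<b_{j+1}\}\ .
\end{equation}

Remove $30\delta$ points from each end of $I_1$. On the remaining interval, consider the injective function $u\mapsto(g(u),u)$, with pairs ordered lexicographically. Suppose that it has a valley $c$ with radius $r'=6\delta$. Take $s=5\delta$ and aim $b_1$ at $c$, that is, aim $a_1$ at $c$ or $a_2$ at $c+r$. The interval $[b_0,b_2)$ contains $c$ and lies within $[c-r',c+r']$. On this interval, $g(u)>g(c)$ for $u<c$, and $g(u)\ge g(c)$ for $u>c$. By~\eqref{eq:fork}, the fork test holds if and only if $c<b_1$. This gives (a).

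\subsection{The remaining case}
We apply Lemma~\ref{lem:valley} a second time, and get an interval $I_2$ on which
\[
 G(a)=\min\{g(u):a\le u<a+r'\}
\]
is monotone. Let $I_3$ be $I_2$ without $30\delta$ points at each end. It has at least $\lambda^4\delta/40$ points.

We make two observations about $G$. First, $G(a)<100\delta$. Indeed, by~\eqref{eq:sorted} it is the length of the common prefix of two suffixes that start less than $10\delta$ apart, and there is no long repetition.

Second, $G(a)\neq G(a+|\Gamma|r')$. Otherwise, the words $f(a+jr')$ for $j=0,\ldots,|\Gamma|+1$ would form a sorted list in which all neighbours have a common prefix of length exactly $G(a)$. These $|\Gamma|+2$ words would continue that prefix in pairwise different ways, by a letter or by ending. This is impossible.

Take $s=7\delta$, so that $b_1-b_0\ge r'$. By~\eqref{eq:fork} and the lemma, the length of the fork is always $G(b_0)$, or always $G(b_1-r')$. Hence there is a number $\sigma\in[0,4\delta]$ with the following property. For $u\in I_3$ and $t=u-\sigma$, the lengths of the forks of $(t,s,Z)$-tuples form the set $G(u+Z)$, and likewise for $Z'$. We will let $Y$ and $Y'$ be the smallest intervals containing $G(u+Z)$ and $G(u+Z')$. It remains to choose $u$.

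For an interval $J=[a,b)$, write $\Delta(J)=|G(b)-G(a)|$. This quantity is additive, since $G$ is monotone. Choose $100\lambda$ disjoint subintervals of $I_3$, each of length $|\Gamma|r'+2\lambda^2\delta$. By the first observation, one of them has $\Delta\le\delta/\lambda$. Let $J_0$ be its middle part of length $|\Gamma|r'$. Let $J_{k+1}$ be $J_k$ extended by $\delta$ on both sides. By the second observation $\Delta(J_0)\ge1$, while $\Delta(J_{\lambda^2})\le n\le(1+1/\lambda)^{\lambda^2}$. So for some $k<\lambda^2$ we have
\[
 \Delta(J_{k+1})\le(1+1/\lambda)\,\Delta(J_k)\ .
\]
Write $J_{k+1}=[a,b+\delta)$, so that $J_k=[a+\delta,b)$. The gap of $Z,Z'$ is $q\delta$. By additivity,
\[
 \sum_{a\le u<b}\Delta([u+h,u+h+q\delta))\ \ge\ q\delta\,\Delta(J_k)\qquad
 \sum_{a\le u<b}\Delta([u,u+\delta))\ \le\ \delta\,\Delta(J_{k+1})\ .
\]
The summands are the gap and the span of the intervals $Y,Y'$ for the given $u$. Hence for some $u$, the span is positive and the quality is at least $q/(1+1/\lambda)$. In particular, $Y$ and $Y'$ are disjoint and have quality at least $q-1/\lambda$. Their span is at most $\Delta(J_{k+1})\le\delta/\lambda$.

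Finally, let $\alpha,\beta$ be as in (b), so that $5\delta\le\beta-\alpha\le9\delta$. The word $\least(\alpha,\beta)$ is $f(\alpha)$ in the case (left), and $f(\beta-r)$ in the case (right). The argument of $f$ lies between $b_0$ and $b_1$, for all tuples of both kinds. So all their forks are prefixes of $\least(\alpha,\beta)$, and we let $w$ be the longest of these forks. Any two suffixes that start in $[\alpha,\beta)$ differ within their first $100\delta$ letters, and these letters are inside $y$. Therefore appending letters does not change their order. This gives (b), and completes the proof of Proposition~\ref{prop:step}.

\section{Alignment}\label{sec:align}
In this section we prove Theorem~\ref{thm:align}. It follows from:

\begin{prop}\label{prop:match}
There are $\AC$ circuits that input encodings of $x$ and $x'$, and output a relation $R$ between their cuts. If $x=x'$, then $R$ consists exactly of the pairs of cuts with the same index.
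\end{prop}

Indeed, we accept if $R$ contains the pair of first cuts, and each pair in $R$ satisfies the following: either both cuts are last, or they are followed by the same letter and the pair of next cuts is in $R$. This check succeeds if $x=x'$. If it succeeds, then $x=x'$ by induction along the words.

To prove the proposition, we iterate Proposition~\ref{prop:step}. The number of iterations is not constant. However, each one works at a smaller scale than the previous one, and this will allow us to guess all of them with $O(\log n)$ bits.

\subsection{What circuits can see}
Fix one encoding. Between two cuts we can read a word over $\Gamma$, either rightwards or leftwards. Two factors of $x$ are equal if and only if their encodings are equal, and this can be tested in $\AC$. By quantifying over cuts, we can also compute common prefixes, least suffixes, least periods and forks, in both directions. The $N$-th power test is in $\AC$ as well, since the encoding of $u^N$ is $N$ times as long as the encoding of $u$.

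Let $d(i,j)$ be the number of letters of $x$ between cuts $i$ and $j$. We can compute in $\AC$ integers such that
\begin{equation}\label{eq:approx}
 \lo(i,j)\le d(i,j)\le\hi(i,j)\qquad\hi(i,j)-\lo(i,j)\le d(i,j)/\lambda^8\ .
\end{equation}
To see this, take the $m=|i-j|$ bits that mark the cuts in this part of the encoding, and repeat each one $\lfloor n/m\rfloor$ times. Fact~\ref{fact:count} gives $d(i,j)$ up to an error of $2m/\lambda^9$. This is enough, because $m$ is at most $d(i,j)$ times the largest width.

\subsection{Programs and certificates}
A \emph{program} is a list of pairs $(t_1,s_1),\ldots,(t_T,s_T)$ with $s_k\ge1$, followed by a final question. It is run on a word $y_0$ over $\Gamma$. The word $y_k$ is the reverse of the fork of the tuple
\[
 (t_k,\ t_k+s_k,\ t_k+2s_k,\ t_k+3s_k)
\]
in $y_{k-1}$. The final question is either ``is $|y_T|\ge m$?'', or a test applied to a tuple $(t,t+s,t+2s,t+3s)$ in $y_T$, with $s\geq1$. The answer is the \emph{value} of the program. It is undefined if some tuple does not fit in its word. Note that the value depends only on $y_0$, and not on any encoding.

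A circuit cannot run a program exactly, so it uses a form of interval arithmetic. A \emph{bundle} in an encoding consists of a direction, a cut $e$ called the \emph{end}, and a set $I$ of cuts that do not come after $e$ in this direction. The words of the bundle are those read from some $i\in I$ to $e$. For a number $m$, let
\[
 \near(m)=\{j:\text{for some $i\in I$, $j$ is between $i$ and $e$, and }\lo(i,j)\le m\le\hi(i,j)\}\ .
\]
The bundle \emph{fits} $(t,s)$ if $\lo(i,e)\ge t+3s$ for all $i\in I$. Its \emph{$(t,s)$-tuples} are the tuples of cuts, increasing in its direction, with $a_j\in\near(t+js)$. Forks and tests of these tuples are evaluated in the word read from $a_0$ to $e$.

A \emph{certificate} for a program and a cut $p$ gives two intervals $W_k,J_k$ of positions of the encoding, for each $k=1,\ldots,T$. It determines bundles $B_0,\ldots,B_T$ as follows.
\begin{itemize}
\item The bundle $B_0$ goes rightwards. Its end is the last cut, and its set is $\{p\}$.
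\item The bundle $B_k$ has the direction opposite to that of $B_{k-1}$. To find its end, read from each cut in $W_k$, in the direction of $B_{k-1}$, as far as the encoding goes, and choose the cut that gives the least word. Its set consists of the cuts in $J_k$ that do not come after this end in the new direction.
\end{itemize}
It is important that $B_k$ depends only on $W_k$, $J_k$ and the parity of $k$, so that all bundles can be computed in parallel.

The certificate \emph{proves} a truth value $v$ if two conditions hold.
\begin{enumerate}
\item For each $k\geq1$, the bundle $B_{k-1}$ fits $(t_k,s_k)$, and the reversed fork of each of its $(t_k,s_k)$-tuples is a word of $B_k$.
\item If the final question is a test at $(t,s)$, then $B_T$ fits $(t,s)$ and the test has value $v$ on all its $(t,s)$-tuples. If it is ``is $|y_T|\ge m$?'', then all cuts $i$ in the set of $B_T$ satisfy $\lo(i,e)\ge m$ when $v$ is true, and $\hi(i,e)<m$ when $v$ is false.
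\end{enumerate}
For a fixed program, cut and certificate, these conditions can be checked in constant depth, by treating all $k$ in parallel.

We say that a program or certificate is \emph{small} if $T\le\lambda/\log_2(\lambda/2)$ and its numbers are restricted as follows.
\begin{itemize}
\item In a program, each $t$ and $s$ has the form $m2^j$ with $m\le\lambda^7$ and $j\le\lambda$. The exponent or threshold in the final question is at most $n$.
\item In a certificate, there is a position $p^*\le n$ such that each endpoint of each interval is, for some $j\le\lambda$, a multiple of $2^j$ within distance $\lambda^92^j$ of $p^*$.
\end{itemize}
Each step is described by $O(\log\lambda)$ bits, and so there are only polynomially many small programs and certificates.

We can now define the relation $R$. It contains a pair of cuts $(p,p')$ unless some small program has small certificates that prove opposite values for $p$ in the first encoding and for $p'$ in the second. This relation is computed in $\AC$.

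\subsection{Correctness}
Suppose that a certificate proves $v$. Run the program on the suffix $y_0$ that starts at $p$. By induction, $y_k$ is defined and is a word of $B_k$. Indeed, if $y_{k-1}$ is read from the cut $i$, then the cuts that lie exactly $t_k+js_k$ letters after $i$ form a $(t_k,s_k)$-tuple of $B_{k-1}$. For the same reason, the value of the program is $v$.

If $x=x'$ and the cuts $p,p'$ have the same index, then they start the same suffix. Opposite values cannot be proved, and so $(p,p')\in R$.

\subsection{Completeness}
Suppose that $x=x'$ and that $p,p'$ have different indices. We build a program and two certificates step by step. After $k$ steps we have a word $y$ of length at most $n$, and disjoint intervals $Z,Z'\subseteq[0,|y|]$ with $\min(Z\cup Z')=0$ and span $\delta_k$. Let $g_k$ be the largest power of two that is at most $\max(1,\delta_k/\lambda^2)$, and let $\eta=g_k-1$. Then
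\[
 \eta\le\delta_k/\lambda^2\qquad\delta_k\le2\lambda^2g_k\ .
\]
We maintain the following invariant.
\begin{enumerate}
\item The quality of $Z,Z'$ is at least $1-2k/\lambda$, and $\delta_k\le n(2/\lambda)^k$.
\item In both encodings, the last $|y|$ letters read before the end of $B_k$ spell $y$. We number the cuts by the corresponding positions of $y$, using negative numbers for earlier cuts.
\item The cuts in the set of $B_k$ have numbers within $\eta$ of $Z$ in the first encoding, and within $\eta$ of $Z'$ in the second.
\end{enumerate}
Initially, $y$ is the longer of the two suffixes, and $Z,Z'$ are the singletons where these suffixes start. Since $\delta_k\ge1$, the invariant implies $k\le\lambda/\log_2(\lambda/2)$. Hence the construction terminates, and the quality is always at least $1/2$.

To make room for errors, extend both $Z$ and $Z'$ by $12\eta$ to the right. The resulting intervals $Z_+,Z'_+$ are disjoint. Their span $\delta=\delta_k+12\eta$ is at most $2\delta_k$, and their quality is smaller than that of $Z,Z'$ by at most $24/\lambda^2$. Note that $\lambda^4\delta\le\lambda^7g_k/2$.

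Suppose first that $|y|<\lambda^4\delta$. By~\eqref{eq:approx}, the lengths of the words in both bundles are known with an error less than $g_k$, that is, at most $\eta$. These lengths are within $\eta$ of $|y|-Z$ and $|y|-Z'$, respectively. The gap of $Z,Z'$ is more than $4\eta$. So some question ``is the length at least $m$?'' has opposite values proved in the two encodings, and we stop.

Otherwise, apply Proposition~\ref{prop:step} to $y,Z_+,Z'_+$, and get $t$ and $s$. Round $t+6\eta$ and $s$ up to multiples of $g_k$, and call the results $\hat t$ and $\hat s$. Both bundles fit $(\hat t,\hat s)$, since $t+3s\le|y|/4$.

Consider a cut in $\near(\hat t+j\hat s)$ in the first encoding. Its number differs from an element of $t+6\eta+js+Z$ by at most $6\eta$. Of this error, $\eta$ comes from the invariant, $4\eta$ comes from rounding, and $\eta$ comes from~\eqref{eq:approx}, because $\hat t+j\hat s\le\lambda^7g_k$. Therefore the $(\hat t,\hat s)$-tuples of the first bundle are $(t,s,Z_+)$-tuples in $y$. Likewise, those of the second bundle are $(t,s,Z'_+)$-tuples.

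In case (a) of the proposition, we use the test at $(\hat t,\hat s)$ as the final question. Opposite values are proved, and we stop.

In case (b), we append $(\hat t,\hat s)$ to the program. The new word is the reverse of $w$, and the new intervals are $|w|-Y$ and $|w|-Y'$. Their span $\delta_{k+1}$ is at most $2\delta_k/\lambda$, and the quality has dropped by at most $24/\lambda^2+1/\lambda\le2/\lambda$. This gives item (1) of the invariant.

In each encoding, let $W_{k+1}$ be the smallest interval whose endpoints are multiples of $g_k$, and which contains the cuts numbered from $t+3\delta$ to $t+10\delta-1$. The rounding adds at most $\eta$ cuts on each side. So the cuts in $W_{k+1}$ are numbered by an interval $[\alpha,\beta)$ as in (b). The end of $B_{k+1}$ is therefore the start of $\least(\alpha,\beta)$, whatever letters follow $y$ in the encoding. An occurrence of $w$ starts at this cut, which gives item (2).

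Let $J_{k+1}$ be the smallest interval whose endpoints are multiples of $g_{k+1}$, and which contains the cuts whose new numbers are in $|w|-Y$. In the second encoding, use $|w|-Y'$ instead. This gives item (3). By (b), the reversed fork of every $(\hat t,\hat s)$-tuple of $B_k$ is a word of $B_{k+1}$, as required of a certificate.

It remains to check smallness. This is clear for the program. For a certificate, let $p^*$ be any cut in the set of $B_T$. The set of $B_k$, the interval $W_{k+1}$ and the set of $B_{k+1}$ all lie in a stretch of $O(\lambda^7g_k)$ letters. The numbers $g_k$ do not increase, and there are at most $\lambda$ steps. So the endpoints of $J_k$ and $W_{k+1}$, which are multiples of $g_k$, are within $O(\lambda^8g_k)$ positions of $p^*$. This is at most $\lambda^9g_k$.

We have shown that $(p,p')\notin R$. This completes the proof of Proposition~\ref{prop:match}, and hence of Theorems~\ref{thm:align} and~\ref{thm:main}.

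\section{Well-formed inputs}\label{sec:promise}
The negative instances in the reduction of Section~\ref{sec:graphs} have unbalanced brackets. One could therefore suspect that the difficulty lies only in checking that the input is a tree. This is not so. We say that circuits \emph{validate} a tree language $L$ if they accept $\ser(t)$ for $t\in L$ and reject $\ser(t)$ for $t\notin L$. They may do anything on other strings.

\begin{thm}
It is undecidable if a regular tree language can be validated by $\AC$ circuits.
\end{thm}
\begin{proof}
Let $L$ be the language from Theorem~\ref{thm:main}. We add leaf labels $\triangleleft,\triangleright,\circ$. A \emph{filler} is a string in $\{\op,\circ\}^*\circ\cl^*$. Define $L'$ by replacing the leaf $*$, in the trees of $L$, with any forest whose serialization is $\triangleleft\,p\,\triangleright$ for a filler $p$ with balanced brackets. This language is regular.

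Suppose that $M$ accepts. We check that the input has the form $u\triangleleft p\triangleright v$, where $p$ is a filler and $u*v\in\ser(L)$. If the input is a tree, then $p$ has equally many opening and closing brackets, and so it is balanced. Hence $L'$ is validated in $\AC$.

Suppose that $M$ rejects. In the document built from $x_1,\ldots,x_n$ and $k$, replace $*$ by
\[
 \triangleleft\ p_1\cdots p_n\circ\cl^{(\ell+1)k}\ \triangleright\ ,
\]
where $p_i=\op^{\ell+1}$ if $x_i=1$, and $p_i=\circ^{\ell+1}$ otherwise. There are now $(\ell+1)(nH+k)$ brackets of each kind, and all the opening ones come first. So the result is always a tree. It belongs to $L'$ if and only if $\sum x_i=k$. By Fact~\ref{fact:maj}, $L'$ cannot be validated in $\AC$.
\end{proof}

\section{Closing remarks}
We have shown that the regular tree languages in $\AC$ have no decidable characterization, even though the regular word languages in $\AC$ have one. Our trees are very simple, since their inner nodes form a single path. The theorem is about serializations, where matching the tags is part of the task. It says nothing about logics that are given the descendant relation, such as those of~\cite{boj,ps}.

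Some questions are left open.
\begin{itemize}
\item Is every regular tree language either in $\AC$, or hard for counting modulo some $m\geq2$? Undecidability does not exclude such a dichotomy.
\item Does the problem become decidable for DTDs, where the labels determine the states of the automaton? Our languages use a hidden state, namely the number $d_i$.
\item How simple can the circuits in Theorem~\ref{thm:align} be? For instance, can $L_{k,l}$ be defined in first-order logic with addition as the only numerical predicate?
\end{itemize}

\end{document}
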